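\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\numberwithin{equation}{section}

\begin{document}
\title[Finite time blow-up of wave maps]{On the finite time blow-up of corotational wave maps of arbitrary energy in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a metric on $S^2\times S^1$ and a point $p$ such that every topologically nontrivial corotational wave map from $\Real^{1+2}$ which equals $p$ near spatial infinity blows up in finite time. There is no assumption on the size of the energy. The main step is a no neck theorem for global solutions.
\end{abstract}

\subjclass[2020]{35L71, 35B44, 58E20}
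\keywords{wave map, finite time blow-up, large data, neck analysis}
\maketitle

\section{Introduction}

Let $N=S^2\times S^1$ be equipped with the metric
\begin{equation}\label{eqn:metric}
g=d\theta^2+dy^2+f(\theta,y)^2d\phi^2,\qquad \theta\in[0,\pi],\quad y,\phi\in\Real/2\pi\mathbb Z .
\end{equation}
Here $f$ is smooth and is positive for $0<\theta<\pi$. We assume that $g$ is flat near the two axes, in the sense that for some $a\in(0,1]$,
\begin{equation}\label{eqn:flat}
f=\theta\quad\mbox{for }\theta\le a,\qquad f=\pi-\theta\quad\mbox{for }\theta\ge\pi-a .
\end{equation}
We extend $f$ to $\Real^2$ so that it is odd in $\theta$ about $0$ and about $\pi$. For an integer $k\ge1$, a map from $\Real^{1+2}$ to $N$ is called $k$-corotational if it has the form
\[
(t,re^{i\vartheta})\mapsto(\theta(t,r),y(t,r),k\vartheta),
\]
with the usual identifications when $\theta\notin[0,\pi]$. It is a wave map if $u=(\theta,y)\in\Real^2$ satisfies
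\begin{equation}\label{eqn:wm}
u_{tt}-u_{rr}-\frac1r u_r+\frac{\nabla V(u)}{r^2}=0,\qquad V=\frac{k^2f^2}{2}.
\end{equation}
The energy
\[
E(u)=\int_0^\infty\Big(\frac12\abs{u_t}^2+\frac12\abs{u_r}^2+\frac{V(u)}{r^2}\Big)r\,dr
\]
is conserved, and it is invariant under the scaling $u(\lambda t,\lambda r)$.

A solution is called smooth if the corresponding map into $N$ is smooth. We consider smooth corotational initial data which, outside a compact set, have zero velocity and are equal to a point $p=(0,y_0)$ of the axis. Such data have a unique smooth solution on a maximal time interval, and the solution is corotational (see \cite{SS}). We have
\[
\theta(t,0)=\ell\pi
\]
for an integer $\ell$ independent of $t$. We say that the data are \emph{topologically nontrivial} if $\ell\neq0$. This includes all data whose projection to $S^2$ has nonzero degree.

By the work of Struwe \cite{Struwe} and of Sterbenz and Tataru \cite{ST}, a wave map into a closed manifold can only become singular by concentrating a harmonic sphere. Singular solutions into the round sphere were constructed by Rodnianski and Sterbenz \cite{RS}, Krieger, Schlag and Tataru \cite{KST} and Rapha\"el and Rodnianski \cite{RR}, and the threshold energy in degree zero was studied by Rodriguez \cite{Rod}. Very recently, Colbrook \cite{Col} produced singular solutions for a large class of closed targets. These results concern special solutions, which near the singularity are perturbations of a concentrating harmonic map. For large data, the soliton resolution theorems \cite{Cote,DKMM,JL} describe all corotational solutions into the round sphere, but they do not tell which solutions have finite lifespan. Concentration in infinite time does occur \cite{Pillai}.

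One would like to have a condition on the initial data that implies finite time blow-up however large the energy is. Blow-up for large data was predicted numerically by Bizo\'n, Chmaj and Tabor \cite{BCT}. To our knowledge, no such condition has been proved for wave maps from $\Real^{1+2}$ into any closed target. We show that there are targets for which topology alone is enough.

\begin{thm}\label{thm:main}
There are a metric \eqref{eqn:metric} on $S^2\times S^1$ and a point $p$ with the following property. For every $k\ge1$, every smooth, topologically nontrivial, $k$-corotational wave map whose initial data equal $(p,0)$ outside a compact set blows up in finite time, both in the future and in the past.
\end{thm}

Theorem \ref{thm:main} comes from a result on global solutions which holds for all the metrics above. By a \emph{bubble attached at $p$} we mean a nonconstant $Q:\Real\to\Real^2$ with
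\begin{equation}\label{eqn:bubble}
Q''=\nabla V(Q),\qquad \int_\Real \abs{Q'}^2+V(Q)\,ds<\infty,\qquad \lim_{s\to+\infty}Q(s)=p .
\end{equation}
In other words, $Q(\log r)$ is a corotational harmonic sphere which sends infinity to $p$.

\begin{thm}\label{thm:noneck}
Let $g$ be given by \eqref{eqn:metric} and \eqref{eqn:flat}. Suppose that a smooth, topologically nontrivial, corotational wave map, with initial data equal to $(p,0)$ outside a compact set, exists for all $t\ge0$. Then there is a bubble attached at $p$.
\end{thm}

It is expected that a topologically nontrivial global solution contains some harmonic sphere. The point of Theorem \ref{thm:noneck} is the position of the sphere. A priori it could be joined to $p$ by a neck running along the axis. A neck of length $L$ between the scales $\lambda$ and $1$ has energy about $L^2/\abs{\log\lambda}$, so no estimate in the energy norm can detect it.

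The plan of deducing finite time blow-up from a no neck theorem comes from the harmonic map flow. It was proposed by Qing and Tian \cite{QT} and carried out by Chen and Li \cite{CL}; see also Topping \cite{Top}. For the heat flow, the energy identity provides times at which the tension field is small in $L^2$, and the neck analysis is elliptic. This is not available for wave maps. Engelstein and Mendelson \cite{EM} adapted Topping's target to wave maps, and the lifespan of their solution may be infinite.

Our substitute is the following. The tension of a neck, which is of size $\abs{\log\lambda}^{-2}$, can only be balanced by kinetic energy trapped at smaller scales. We prove that at a well chosen time, the solution at radius $r$ is static up to an error which is a \emph{power} of $r$, however many bubbles it contains. For this we regard $r$ as the evolution variable and estimate time differences of high order. The underlying principle, that a solution which does not radiate must be static, is familiar from the work of Duyckaerts, Kenig and Merle \cite{DKM}. We need neither a modulation analysis nor any nondegeneracy of the bubbles.

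The decay estimate is proved in Section \ref{sec:decay}. In Section \ref{sec:neck}, we use it to show that the outermost neck has no length. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:noneck} and Theorem \ref{thm:main}.

\begin{rem}
Both the corotational symmetry and the flatness \eqref{eqn:flat} are used in the proof. The latter makes \eqref{eqn:wm} linear in the neck regions. We make no claim about the conjecture in \cite{BCT}, which concerns the round sphere, where a bubble is attached at each pole.
\end{rem}

\section{Decay of the time dependence}\label{sec:decay}

In this section and the next, $u$ is a smooth solution of \eqref{eqn:wm} with $E(u)\le E$. Constants may depend on $E$, $k$ and $f$, but not on $u$. We write $\partial u=(u_t,u_r)$ and
\[
\delta_hw(t,r)=w(t+h,r)-w(t,r).
\]
For a function $w$, set
\[
\norm{w}_{t_0,r,H}^2=\frac1r\int_{t_0-H}^{t_0+H}\big(\abs{w}^2+r^2\abs{\partial w}^2\big)(t,r)\,dt .
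\]
The scale invariant quantity
\[
\omega(t_0,r)=\sup_{\abs h\le 2r}\norm{\delta_hu}_{t_0,r,2r}
\]
measures how far $u$ is from being static near the time $t_0$ at the radius $r$. Our aim is

\begin{thm}\label{thm:decay}
There are $\eta_*>0$, $\gamma\in(0,\frac12]$ and $C$ such that the following holds. If $u$ is defined for $t\ge-10$ and $\omega(0,1)\le\eta$, where $0<\eta\le\eta_*$, then there is $t_*\in[-\frac14,\frac14]$ such that
\[
\omega(t_*,r)\le C(\eta r)^\gamma\qquad\mbox{for all }0<r\le\tfrac12 .
\]
\end{thm}

\subsection{Sideways estimates}

\begin{lem}\label{lem:apriori}
If $H\ge r$ and $u$ is defined for $\abs{t-t_0}\le H+2r$, then
\begin{equation}\label{eqn:apriori}
\frac1H\int_{t_0-H}^{t_0+H}r^2\abs{\partial u}^2(t,r)\,dt\le C .
\end{equation}
In particular, $\omega\le C$.
\end{lem}

\begin{proof}
It is enough to treat $H=r$. For $r\le R\le2r$, let
\[
S(R)=\int_{t_0-R}^{t_0+R}\abs{\partial u}^2(t,R)\,dt .
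\]
By \eqref{eqn:wm},
\[
\partial_r\abs{\partial u}^2=2\partial_t(u_t\cdot u_r)-\frac2r\abs{u_r}^2+\frac{2}{r^2}u_r\cdot\nabla V(u).
\]
The boundary terms in $S'$ have the form $\abs{\partial u}^2\pm2u_t\cdot u_r$, which is nonnegative. Since $\nabla V$ is bounded, $S'\ge-3S/R-C/R^2$. Hence $S(r)\le C(S(R)+1/r)$. We average over $R$ and use $\int_r^{2r}S\,dR\le 8E$ to get \eqref{eqn:apriori}. The bound on $\omega$ follows because $\delta_hu$ is an integral of $u_t$.
\end{proof}

\begin{lem}\label{lem:sideways}
There is $b\ge1$ with the following property. Let $0<r'\le r$, and suppose that
\begin{equation}\label{eqn:linear}
w_{tt}-w_{rr}-\frac1rw_r+\frac{M}{r^2}w=0
\end{equation}
on $\{(t,R): r'\le R\le r,\ \abs{t-t_0}\le H+R-r'\}$, where $M$ is a matrix valued function with $\abs M\le\sup\abs{\nabla^2V}$. Then
\[
\norm{w}_{t_0,r',H}\le(r/r')^b\norm{w}_{t_0,r,H+r-r'} .
\]
\end{lem}

\begin{proof}
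Let $S(R)=\norm{w}^2_{t_0,R,H+R-r'}$. The equation gives
\[
\partial_r\Big(\frac{\abs w^2}{r}+r\abs{\partial w}^2\Big)
=2r\partial_t(w_t\cdot w_r)+\abs{w_t}^2-\abs{w_r}^2+\frac2r w_r\cdot(w+Mw)-\frac{\abs w^2}{r^2}.
\]
The boundary terms in $S'$ are again nonnegative. Thus $S'\ge-2bS/R$ for a constant $b$, and we integrate.
\end{proof}

For any $h$, the function $w=\delta_hu$ solves \eqref{eqn:linear} with $M$ an average of values of $\nabla^2V$. Therefore, for $r'\le r$,
\begin{equation}\label{eqn:shift}
\omega(t',r')\le(r/r')^b\,\omega(t,r)\qquad\mbox{if }\abs{t'-t}\le r-r' .
\end{equation}
Taking $h=t'-t$ and using the Sobolev inequality in the time variable, we also get
\begin{equation}\label{eqn:osc}
\abs{u(t',r')-u(t,r')}\le C(r/r')^b\,\omega(t,r)\qquad\mbox{if }\abs{t'-t}\le 2r .
\end{equation}

These estimates lose a power of $r/r'$. The next lemma gains one.

\subsection{The estimate in a flat region}

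Fix an integer $\nu\ge\max\{2b+1,6\}$ and set
\[
D=\nu+2,\qquad B=D+1,\qquad \sigma=\frac1{4D^2},\qquad c=\frac1{8\nu}.
\]

\begin{lem}\label{lem:flat}
Suppose that $u$ is defined for $t\ge-2B$ and that, for some integer $j$,
\[
\abs{\theta-j\pi}<a\qquad\mbox{on }\{\abs t\le B,\ \sigma\le r\le1\}.
\]
Then there are $\bar t\in[-1,1]$ and $\rho\in[0,\sigma]$ such that
\begin{equation}\label{eqn:flatdecay}
\omega(\bar t,r)\le Cr^{c}\qquad\mbox{for all }r>0\mbox{ with }\rho\le r\le1 ,
\end{equation}
and either $\rho=0$ or $\abs{\theta(\bar t,\rho)-j\pi}=a$.
\end{lem}

\begin{proof}
\emph{Step 1. The choice of $\bar t$.}
Let $G(t)=\abs{\partial u(t,1)}^2$ for $\abs t\le B$, and $G(t)=0$ otherwise. By Lemma \ref{lem:apriori}, $\int G\le C$. The Hardy--Littlewood maximal inequality gives $t_0\in[-\frac12,\frac12]$ such that
\[
\int_{t_0-H}^{t_0+H}G(t-1)+G(t+1)\,dt\le CH\qquad\mbox{for all }H>0 .
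\]
For $\abs t\le B$, let
\[
\lambda(t)=\sup\big(\{0\}\cup\{r\in(0,1]:\abs{\theta(t,r)-j\pi}\ge a\}\big)\le\sigma .
\]

We use a standard point picking argument, starting from $t_0$. If we are at $t$ and there is $t'\in[-B,B]$ with $\lambda(t')>2\lambda(t)+(t'-t)^2$, we move to $t'$. After the first move $\lambda$ is positive, and each move at least doubles it. So the process stops, at a time $\bar t$. Put $\rho=\lambda(\bar t)$. A move to $t'$ has length less than $\sqrt{\lambda(t')}$, and so $\abs{\bar t-t_0}\le4\sqrt\rho\le\frac14$. We conclude that
\begin{equation}\label{eqn:cusp}
\lambda(t)\le2\rho+(t-\bar t)^2\qquad\mbox{for }\abs t\le B,
\end{equation}
and
\begin{equation}\label{eqn:morrey}
\int_{\bar t-H}^{\bar t+H}G(t-1)+G(t+1)\,dt\le C(H+\sqrt\rho)\qquad\mbox{for all }H>0.
\end{equation}
If $\rho>0$, then $\abs{\theta(\bar t,\rho)-j\pi}=a$ by continuity.

It remains to prove \eqref{eqn:flatdecay}. By \eqref{eqn:shift} and the bound $\omega\le C$, it suffices to do so at a radius $r_0\ge4\rho$ which is smaller than a suitable constant. Set
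\[
\Lambda=r_0^{-1/(4\nu)},\qquad H=\Lambda r_0,\qquad R=\Lambda^2r_0 .
\]
We may assume that $\Lambda\ge2$. Note that $R\le r_0^{3/4}$.

\medskip
\emph{Step 2. The region where the equation is linear.}
We claim that $\abs{\theta-j\pi}<a$ on
\[
\Omega=\{(t,r):r_0\le r\le1,\ \abs{t-\bar t}\le D\max(r,R)\}.
\]
For $r\ge\sigma$, this is the assumption. For $R\le r<\sigma$, \eqref{eqn:cusp} gives $\lambda(t)\le r/2+D^2r^2<r$. For $r_0\le r\le R$, it gives $\lambda(t)\le r_0/2+D^2r_0^{3/2}<r_0$, since $r_0$ is small. This proves the claim.

By \eqref{eqn:flat}, we have $\nabla V(u)=(k^2(\theta-j\pi),0)$ on $\Omega$. Fix $h$ with $\abs h\le H$ and put $w_n=\delta_h^nu$. For $1\le n\le\nu$, the function $w_n$ solves \eqref{eqn:linear} with $M=\operatorname{diag}(k^2,0)$ on
\[
\{r_0\le r\le1,\ \abs{t-\bar t}\le(D-n)\max(r,R)\}.
\]

\medskip
\emph{Step 3. Differences of order $\nu$ are small.}
For $R\le r\le1$ and $0\le n\le\nu$, let $I_n(r)=\{\abs{t-\bar t}\le(D-n)r\}$ and
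\[
\psi_n=\sqrt r\,w_n,\qquad A_n(r)=\norm{\partial_t\psi_n(\cdot,r)}_{L^2(I_n(r))}.
\]
Lemma \ref{lem:apriori} gives $A_0\le C$. Let $n\ge1$. Since $\abs h\le r$, we have
\begin{equation}\label{eqn:gain}
\norm{\psi_n(\cdot,r)}_{L^2(I_n(r))}\le HA_{n-1}(r).
\end{equation}
Moreover,
\[
(\partial_t^2-\partial_r^2)\psi_n=r^{-2}\big(\tfrac14-M\big)\psi_n .
\]
Integrating along the characteristics, we obtain for $t\in I_n(r)$
\begin{align*}
\abs{(\partial_t\pm\partial_r)\psi_n(t,r)}\le{}&\abs{(\partial_t\pm\partial_r)\psi_n(t\mp(1-r),1)}\\
&+C\int_r^1\abs{\psi_n(t\mp(r'-r),r')}\frac{dr'}{r'^2}.
\end{align*}
Here $t\mp(r'-r)\in I_n(r')$. The first term on the right involves $\partial u(\cdot,1)$ only at times in $[-B,B]$ which are within distance $Br$ of $\bar t\mp1$. Taking $L^2$ norms and using \eqref{eqn:morrey} and \eqref{eqn:gain}, we find
\[
\norm{\partial\psi_n(\cdot,r)}_{L^2(I_n(r))}\le C(r+\sqrt\rho)^{1/2}+CH\int_r^1A_{n-1}(r')\frac{dr'}{r'^2}.
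\]
Observe that $(r'+\sqrt\rho)^{1/2}\le(r'/r)^{1/2}(r+\sqrt\rho)^{1/2}$ for $r'\ge r$, and that $H\le r$. Induction on $n$, together with \eqref{eqn:gain}, now gives
\[
\norm{\partial\psi_n(\cdot,r)}_{L^2(I_n(r))}+\frac1r\norm{\psi_n(\cdot,r)}_{L^2(I_n(r))}
\le C(r+\sqrt\rho)^{1/2}+C\Big(\frac Hr\Big)^n .
\]

We take $n=\nu$ and $r=R$. Since $(R+\sqrt\rho)^{1/2}\le Cr_0^{1/4}=C\Lambda^{-\nu}$ and $H/R=\Lambda^{-1}$, this yields
\[
\norm{w_\nu}_{\bar t,R,2R}\le C\Lambda^{-\nu}.
\]
Next we apply Lemma \ref{lem:sideways} between the radii $R$ and $r_0$. The loss is $\Lambda^{2b}$, and $b$ does not depend on $\nu$. By the choice of $\nu$,
\begin{equation}\label{eqn:high}
\norm{\delta_h^\nu u}_{\bar t,r_0,R}\le C\Lambda^{2b-\nu}\le C\Lambda^{-1}\qquad\mbox{for all }\abs h\le H .
\end{equation}

\medskip
\emph{Step 4. First differences are small.}
Let $F(t)=(u,r_0u_t,r_0u_r)(t,r_0)$. Choose $\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$. As in the proof of Jackson's approximation theorem, define
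\[
\tilde F(t)=F(t)-(-1)^\nu\int\varphi(\tau)\,\delta^\nu_{\tau H}F(t)\,d\tau=\int K(\tau)F(t+\tau H)\,d\tau ,
\]
where
\[
K(\tau)=\sum_{i=1}^\nu(-1)^{i+1}\binom\nu i\frac{\varphi(\tau/i)}{i}\in C_c^\infty(0,\nu).
\]
Since $4r_0\le R$, the estimate \eqref{eqn:high} implies
\begin{equation}\label{eqn:rough}
\frac1{r_0}\int_{\bar t-4r_0}^{\bar t+4r_0}|F-\tilde F|^2\,dt\le C\Lambda^{-2}.
\end{equation}

To estimate $\tilde F'$, let $F_0=(u(\bar t,H),0,0)$ and consider the interval $\abs{t-\bar t}\le DH$. On this interval the average of $r_0\abs{\partial u(t,r_0)}$ is bounded, by Lemma \ref{lem:apriori}. The same lemma at the radius $H$ gives $\abs{u(t,H)-u(\bar t,H)}\le C$. The energy bound gives $\abs{u(t,r_0)-u(t,H)}\le C\sqrt{\log\Lambda}$. So the average of $\abs{F-F_0}$ is at most $C\Lambda^{1/2}$. Since $\int K'=0$, it follows that
\[
|\tilde F'(t)|\le CH^{-1}\Lambda^{1/2}=Cr_0^{-1}\Lambda^{-1/2}\qquad\mbox{for }\abs{t-\bar t}\le4r_0 .
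\]
Combining this with \eqref{eqn:rough}, we get $\omega(\bar t,r_0)\le C\Lambda^{-1/2}=Cr_0^{c}$.
\end{proof}

\begin{rem}
The bounds for $F-F_0$ on the long interval are essential in Step 4. The linear equation for $\theta$ has solutions such as $t\,r^{-k}$, which are not static but whose higher differences vanish. The point picking in Step 1 is what keeps the solution in the flat region on such a long interval.
\end{rem}

\subsection{Proof of Theorem \ref{thm:decay}}

The idea is to use Lemma \ref{lem:flat} in the necks and \eqref{eqn:shift} across the bubbles. Only boundedly many steps are needed, because each bubble costs a definite amount of energy.

Precisely, there is $e_0>0$ such that
\begin{equation}\label{eqn:cost}
\operatorname{dist}(\theta(t,r),\pi\mathbb Z)\ge\frac a2\quad\Longrightarrow\quad
\int_{r/2}^r\Big(\frac12\abs{u_r}^2+\frac{V(u)}{r'^2}\Big)(t,r')\,r'dr'\ge e_0 .
\end{equation}
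Indeed, either $\theta(t,\cdot)$ varies by at least $a/4$ on $[r/2,r]$, or $V(u)$ is bounded from below there. Fix an integer $m_0>E/e_0$ and let
\[
\beta=\frac{c}{1+b+c}.
\]

We construct points $(t_i,r_i)$, starting from $(t_0,r_0)=(0,1)$, such that
\begin{equation}\label{eqn:steps}
\abs{t_{i+1}-t_i}\le r_i/8,\qquad 0\le r_{i+1}\le r_i/8,
\end{equation}
and, as long as $r_i>0$,
\begin{equation}\label{eqn:ind}
\omega(t_i,r_i)\le\eta_i:=C_i(\eta r_i)^{\beta^i}.
\end{equation}
The constants $C_i$ do not depend on $\eta$. So by the choice of $\eta_*$, we may assume that $\eta_0,\dots,\eta_{m_0}$ are as small as we like. It follows from \eqref{eqn:steps} that
\begin{equation}\label{eqn:close}
\abs{t_{i'}-t_i}\le r_i/4\qquad\mbox{for }i'\ge i .
\end{equation}

Suppose that $i<m_0$ and $r_i>0$. The intervals $[\sigma R/2,R]$ with $R=B^{-1}(\sigma/4)^lr_i$, $0\le l<m_0$, are disjoint. At time $t_i$, one of them carries energy less than $e_0$. Denote the corresponding $R$ by $R_i$. Then
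\[
C^{-1}r_i\le R_i\le r_i/B .
\]
By \eqref{eqn:cost} and continuity, there is $j$ such that $\abs{\theta(t_i,r)-j\pi}<a/2$ for $\sigma R_i\le r\le R_i$. Since $\eta_i$ is small, \eqref{eqn:osc} shows that $\abs{\theta(t,r)-j\pi}<a$ for these $r$ and for $\abs{t-t_i}\le BR_i$.

Hence Lemma \ref{lem:flat} applies to $u(t_i+R_it,R_ir)$. With $\bar t$ and $\rho$ given by the lemma, we put
\[
t_{i+1}=t_i+R_i\bar t,\qquad r_{i+1}=R_i\rho .
\]
Then \eqref{eqn:steps} holds, and
\begin{equation}\label{eqn:exit}
r_{i+1}=0\qquad\mbox{or}\qquad\operatorname{dist}(\theta(t_{i+1},r_{i+1}),\pi\mathbb Z)=a .
\end{equation}
Let $r>0$ satisfy $r_{i+1}\le r\le r_i/2$. By \eqref{eqn:flatdecay} (or by $\omega\le C$, if $r>R_i$) and by \eqref{eqn:shift},
\[
\omega(t_{i+1},r)\le C(r/r_i)^c\qquad\mbox{and}\qquad\omega(t_{i+1},r)\le(r_i/r)^b\eta_i .
\]
We multiply the first bound to the power $1-\beta$ by the second to the power $\beta$. Since $c(1-\beta)-b\beta=\beta$, we obtain
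\begin{equation}\label{eqn:between}
\omega(t_{i+1},r)\le C(\eta_ir/r_i)^\beta\le C_{i+1}(\eta r)^{\beta^{i+1}} .
\end{equation}
If $r_{i+1}>0$, this contains \eqref{eqn:ind} for $i+1$.

We claim that $r_m=0$ for some $m\le m_0$. Otherwise \eqref{eqn:exit}, \eqref{eqn:close} and \eqref{eqn:osc} give
\[
\operatorname{dist}(\theta(t_{m_0},r_i),\pi\mathbb Z)\ge a-C\eta_i\ge a/2\qquad\mbox{for }1\le i\le m_0 .
\]
The intervals $[r_i/2,r_i]$ are disjoint. By \eqref{eqn:cost}, the energy at time $t_{m_0}$ would be at least $m_0e_0>E$, which is impossible.

Set $t_*=t_m$ and $\gamma=\beta^{m_0}$. Given $0<r\le\frac12$, choose $i<m$ with $r_{i+1}<2r\le r_i$. If $2r\le r_i/2$, then $\abs{t_*-t_{i+1}}\le r$, and \eqref{eqn:shift} and \eqref{eqn:between} give
\[
\omega(t_*,r)\le2^b\omega(t_{i+1},2r)\le C(\eta r)^\gamma .
\]
If $2r>r_i/2$, then $\abs{t_*-t_i}\le r_i-r$, and \eqref{eqn:shift} and \eqref{eqn:ind} give $\omega(t_*,r)\le4^b\eta_i\le C(\eta r)^\gamma$. This proves Theorem \ref{thm:decay}.

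\section{The length of the outermost neck}\label{sec:neck}

The purpose of this section is to prove

\begin{prop}\label{prop:neck}
Let $u_n=(\theta_n,y_n)$ be smooth solutions of \eqref{eqn:wm} for $t\ge-10$, with $E(u_n)\le E$ and $\theta_n(t,0)=\ell\pi\ne0$. Suppose that $u_n\to p=(0,y_0)$ locally uniformly on $[-2,2]\times(0,1]$, and that the quantity $\omega(0,1)$ of $u_n$ tends to zero. Then there is a bubble attached at $p$.
\end{prop}

We first show that a time average of $u$ almost solves the static equation. Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and $\int\varphi=1$. Given $t_*$, and writing $r=e^s$, define
\[
U(s)=\int\varphi(\tau)\,u(t_*+r\tau,r)\,d\tau,\qquad
W(s)=\int\varphi(\tau)\,r u_r(t_*+r\tau,r)\,d\tau .
\]

\begin{lem}\label{lem:ode}
We have $\abs W\le C$ and
\[
\abs{U(s)-u(t_*,e^s)}+\abs{U'(s)-W(s)}+\abs{W'(s)-\nabla V(U(s))}\le C\omega(t_*,e^s).
\]
\end{lem}

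\begin{proof}
The bound on $W$ follows from Lemma \ref{lem:apriori}. Let
\[
v(\tau,s)=u(t_*+e^s\tau,e^s),\qquad z=v_s-\tau v_\tau .
\]
Then $v_\tau=ru_t$ and $z=ru_r$, and \eqref{eqn:wm} becomes
\[
z_s-\tau z_\tau=v_{\tau\tau}+\nabla V(v).
\]
Fix $s$ and write $\omega=\omega(t_*,e^s)$. By \eqref{eqn:osc}, the oscillation of $v$ on $\abs\tau\le1$ is at most $C\omega$. In particular, the mean value of $v_\tau$ on $(-1,1)$ is $O(\omega)$. By the definition of $\omega$,
\[
\int_{-1}^1\int_{-1}^1\abs{v_\tau(\tau)-v_\tau(\tau')}^2+\abs{z(\tau)-z(\tau')}^2\,d\tau\,d\tau'\le C\omega^2 .
\]
Hence, if $\bar z$ is the mean value of $z$ on $(-1,1)$,
\[
\norm{v_\tau}_{L^2(-1,1)}+\norm{z-\bar z}_{L^2(-1,1)}\le C\omega .
\]
The lemma follows from these bounds and the identities
\[
U'=W+\int\varphi\,\tau v_\tau\,d\tau,\qquad
W'=\int\varphi\,\nabla V(v)-\varphi'v_\tau-(\tau\varphi)'(z-\bar z)\,d\tau . \qedhere
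\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
For large $n$, let $t_n$ be the time given by Theorem \ref{thm:decay} for $u_n$, and let $U_n$, $W_n$ be the averages at that time. There are $\varepsilon_n\to0$ such that, for $s\le-1$,
\begin{equation}\label{eqn:approx}
\abs{U_n-u_n(t_n,e^s)}+\abs{U_n'-W_n}+\abs{W_n'-\nabla V(U_n)}\le\varepsilon_ne^{\gamma s}.
\end{equation}
Also $U_n\to p$ locally uniformly on $(-\infty,-1]$. We write $U_n=(\Theta,Y)$ and $W_n=(P,q)$, omitting the index.

Consider the Pohozaev quantity $I=\abs{W_n}^2-2V(U_n)$. By \eqref{eqn:approx}, $\abs{I'}\le C\varepsilon_ne^{\gamma s}$. Since $u_n$ is smooth at the origin, $\Theta\to\ell\pi$ and $W_n\to0$ as $s\to-\infty$. So $I\to0$ as $s\to-\infty$, and
\begin{equation}\label{eqn:poho}
\abs{I(s)}\le C\varepsilon_ne^{\gamma s}.
\end{equation}

Because $\ell\ne0$, there is a largest $s_n\le-1$ with $\abs{\Theta(s_n)}=a$. Because $U_n\to p$ locally uniformly, $s_n\to-\infty$. The interval $[s_n,-1]$ is the outermost neck. On it, $2V(U_n)=k^2\Theta^2$. The functions $\alpha_\pm=P\pm k\Theta$ are bounded there, and
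\[
\alpha_+'=k\alpha_++O(\varepsilon_ne^{\gamma s}),\qquad q'=O(\varepsilon_ne^{\gamma s}),\qquad I=\alpha_+\alpha_-+q^2 .
\]
Since $\gamma<k$, the first equation gives
\[
\abs{\alpha_+(s_n)}\le Ce^{ks_n}+C\varepsilon_n\int_{s_n}^{-1}e^{k(s_n-s)}e^{\gamma s}\,ds\le Ce^{\gamma s_n}.
\]
Together with \eqref{eqn:poho}, this implies $q(s_n)^2\le Ce^{\gamma s_n}$. Therefore
\[
\abs{Y'(s)}\le Ce^{\gamma s_n/2}+C\varepsilon_ne^{\gamma s}\qquad\mbox{on }[s_n,-1],
\]
and
\[
\abs{Y(s_n)-Y(-1)}\le C\abs{s_n}e^{\gamma s_n/2}+C\varepsilon_n\to0 .
\]
So the neck does not move along the axis.

After passing to a subsequence, we have shown that
\[
U_n(s_n)\to(\pm a,y_0),\qquad W_n(s_n)\to(\mp ka,0).
\]
Let $Q$ solve $Q''=\nabla V(Q)$ with these limits as its data at $s=0$. Then
\[
Q(s)=(\pm ae^{-ks},y_0)\qquad\mbox{for }s\ge0,
\]
and $\abs{Q'}^2=2V(Q)$ on $\Real$. By \eqref{eqn:approx} and Gronwall's inequality, $U_n(s_n+\cdot)\to Q$ locally uniformly. Finally, $\sqrt V$ is Lipschitz, so
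\[
\int_{-\infty}^{-1}V(U_n)\,ds\le2\int_0^\infty V(u_n(t_n,r))\frac{dr}r+C\varepsilon_n^2\le2E+C\varepsilon_n^2 .
\]
By Fatou's lemma, $\int_\Real V(Q)\,ds<\infty$. Hence $Q$ satisfies \eqref{eqn:bubble}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:noneck}]
We have to find rescalings of the global solution $u$ to which Proposition \ref{prop:neck} applies. For this we use the monotonicity of the energy on hyperboloids, as in \cite{ST}, and Lemaire's argument \cite{Lemaire} for harmonic maps with constant boundary value.

By finite speed of propagation, we may translate time so that $u$ is defined for $t\ge T_0$, where $T_0>1$, and $u=p$ for $r\ge t-1$. In the coordinates
\[
t=e^\tau\cosh\chi,\qquad r=e^\tau\sinh\chi,\qquad\tau\ge\log T_0,
\]
we have $u=p$ for $\chi\ge\tau$, and \eqref{eqn:wm} reads
\begin{equation}\label{eqn:hyp}
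u_{\tau\tau}+u_\tau-u_{\chi\chi}-\coth\chi\,u_\chi+\frac{\nabla V(u)}{\sinh^2\chi}=0 .
\end{equation}
The quantity
\[
\mathcal H(\tau)=\int_0^\infty\Big(\frac12\abs{u_\tau}^2+\frac12\abs{u_\chi}^2+\frac{V(u)}{\sinh^2\chi}\Big)\sinh\chi\,d\chi
\]
is finite, and $\mathcal H'=-\int\abs{u_\tau}^2\sinh\chi\,d\chi$. Thus $\mathcal H$ is bounded, and
\[
\int_{\log T_0}^\infty\int_0^\infty\abs{u_\tau}^2\sinh\chi\,d\chi\,d\tau<\infty .
\]
Let $s=\log\tanh(\chi/2)\in(-\infty,0)$, so that $ds=d\chi/\sinh\chi$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn:bdry}
\abs{u(\tau,\chi)-p}\le C\abs s^{1/2}.
\end{equation}

Consider $v_n(\tau,\chi)=u(\tau+n,\chi)$ on compact subsets of $\Real\times(0,\infty)$. The derivatives $\partial_\tau v_n$ and $\partial_\chi v_n$ are bounded in $L^\infty_\tau L^2_\chi$, so the $v_n$ are equicontinuous. Moreover $\partial_\tau v_n\to0$ in $L^2$. A subsequence therefore converges locally uniformly to a solution $v$ of \eqref{eqn:hyp} which is independent of $\tau$. As a function of $s$, it satisfies
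\[
v_{ss}=\nabla V(v),\qquad\int_{-\infty}^0\abs{v_s}^2+V(v)\,ds<\infty,
\]
and $v(0)=p$ by \eqref{eqn:bdry}. The function $\abs{v_s}^2-2V(v)$ is constant and integrable, so it vanishes. Hence $v_s(0)=0$. Since $\nabla V(p)=0$, we get $v\equiv p$.

Now let $\xi$ be a cut-off function with compact support in $\Real\times(0,\infty)$. Multiplying \eqref{eqn:hyp} by $\xi^2(v_n-p)$ and integrating by parts, we find
\[
\iint\xi^2\abs{\partial_\chi v_n}^2\le\iint\xi^2\abs{\partial_\tau v_n}^2+C\sup_{\operatorname{supp}\xi}\abs{v_n-p}\to0 .
\]

In the original coordinates, $v_n(t,r)=u(e^nt,e^nr)$. We have proved that along the subsequence, $v_n\to p$ locally uniformly and $\partial v_n\to0$ in $L^2_{loc}$ on $\{0<r<t\}$. By Fubini's theorem, there are $\mu_n\in[\frac1{40},\frac1{20}]$ such that
\[
\int_{4/5}^{6/5}\abs{\partial v_n}^2(t,\mu_n)\,dt\to0 .
\]
For large $n$, the solutions $u_n(t,r)=v_n(1+\mu_nt,\mu_nr)$ are defined for $t\ge-10$. They have the same energy and the same $\ell$ as $u$. They converge to $p$ locally uniformly on $[-2,2]\times(0,1]$, and their quantities $\omega(0,1)$ tend to zero. Proposition \ref{prop:neck} now gives a bubble attached at $p$.
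\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:noneck} and time reversal, it suffices to construct $f$ so that, for every $k$, no bubble is attached at $p=(0,0)$. We take $a=\frac12$.

Suppose that $Q$ is a bubble attached at $p$. For large $s$, the equation in \eqref{eqn:bubble} is linear, and so $Q(s)=(c_0e^{-ks},0)$ with $c_0\neq0$. Since $V$ is even in $\theta$, we may assume that $c_0>0$. After a translation in $s$, the curve $(\theta,y)(x)=Q(-x/k)$ solves
\begin{equation}\label{eqn:orbit}
(\theta,y)''=\nabla(f^2/2),\qquad(\theta,y)(x)=(e^x/2,0)\quad\mbox{for }x\le0 .
\end{equation}
This problem has a unique solution, which does not depend on $k$, and it satisfies $\theta'^2+y'^2=f^2$. We will choose $f$ so that this solution has infinite energy.

Let $\zeta\ge0$ be a smooth function supported in $(\frac12,1)$, not identically zero. For $0\le\theta\le1$, define $f$ by
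\[
f^2=\theta^2+2\varepsilon\zeta(\theta)\sin y ,
\]
where $\varepsilon>0$ is small. As long as $\theta\le1$, the equation \eqref{eqn:orbit} is
\[
\theta''=\theta+\varepsilon\zeta'(\theta)\sin y,\qquad y''=\varepsilon\zeta(\theta)\cos y .
\]
For $\varepsilon=0$, the solution is $(e^x/2,0)$. Hence for small $\varepsilon>0$, the solution reaches $\theta=1$ with $\theta'>0$, and $\abs y<1$ until then. At that moment $y'=\mu$ for some $\mu\in(0,\frac12)$. We fix such an $\varepsilon$.

For $1\le\theta\le\pi$, let $f=f_0(\theta)$, where $f_0$ is smooth and satisfies

(1) $f_0=\theta$ near $\theta=1$, and $f_0=\pi-\theta$ for $\theta\ge\pi-\frac12$;

(2) $f_0>0$ on $[1,\pi)$, and $f_0>\mu$ on $[1,2)$;

(3) $f_0(2)=\mu$ and $f_0'(2)=0$.

\noindent This defines a smooth metric \eqref{eqn:metric} satisfying \eqref{eqn:flat}.

While $1\le\theta<2$, the solution of \eqref{eqn:orbit} has
\[
y'=\mu,\qquad\theta'^2=f_0(\theta)^2-\mu^2>0,
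\]
so $\theta$ keeps increasing. It cannot reach $2$. Indeed, it would arrive there with $\theta'=0$, and by (3) the curve $\theta\equiv2$, $y'\equiv\mu$ would be a different solution with the same data. Therefore $\theta\in[1,2)$ and $f\ge\mu$ along the solution for all large $x$. This gives $\int V(Q)\,ds=\infty$, contrary to \eqref{eqn:bubble}.

Thus no bubble is attached at $p$, and Theorem \ref{thm:main} is proved.
\end{proof}

\begin{rem}
If the target is allowed to be noncompact, the conclusion of Theorem \ref{thm:main} can hold at every point of the axis. In the proof of Theorem \ref{thm:noneck}, periodicity in $y$ is only used to bound $f$ and its derivatives and to bound $V$ from below away from the axes. So the theorem applies to $S^2\times\Real$ with
\[
f^2=f_0(\theta)^2+\zeta(\theta)(1+\tanh y),
\]
where now $f_0>0$ on $(0,\pi)$ satisfies \eqref{eqn:flat}, and $\zeta\ge0$ is nonzero and supported in $(a,\pi-a)$. Along a bubble, $y''\ge0$ and $y'\to0$ at both ends. Hence $y$ is constant and $\zeta(\theta)\equiv0$ along the bubble. But then $\theta'^2=k^2f_0(\theta)^2$, which forces $\abs\theta$ to run through all of $(0,\pi)$. So there is no bubble attached at any point $(0,y_0)$.
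\end{rem}

\end{document}
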